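\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\ppi}{\boldsymbol{\pi}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Der}{Der}
\newcommand{\Lb}{\mathrm{Lip}_b}
\newcommand{\Lbs}{\mathrm{Lip}_{bs}}

\title{Sobolev and BV spaces via partial derivations:\\ equivalence, tensorization and failure of strong density}
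\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the equivalence of the Sobolev spaces defined by integration by parts, by relaxation and by plans from $L^p$ to Banach function spaces. For rearrangement invariant norms we prove that, on a product of metric measure spaces, it is enough to integrate by parts in one variable at a time. This solves the tensorization problem for $W^{1,p}$ and $BV$ with no structural assumption on the factors. We also show that Lipschitz functions need not be dense in norm in $W^{1,p}$, even on a compact space.
\end{abstract}

\section*{Introduction}

On a complete separable metric measure space $(X,\sfd,\mm)$, Sobolev functions can be defined by approximation with Lipschitz functions or by their behaviour along curves. The two definitions agree for $1<p<\infty$ by \cite{AGS13}, and for $BV$ by \cite{ADM}. Di Marino \cite{DM} gave a third definition, based on the formula
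$$\int_X \bb(f)\dd\mm=-\int_X f\dive\bb\dd\mm,$$
where $\bb$ ranges over the derivations with $|\bb|,\dive\bb\in L^q$. He proved that it yields the same spaces and the same gradients. The equivalence was later extended to $p=1$ by Ambrosio, Ikonen, Lu\v{c}i\'c and Pasqualetto \cite{AILP1}, building on Eriksson-Bique \cite{EB}, and further notions of $BV$ were identified in \cite{APS}.

In $\R^N$ the classical theory says more. The weak gradient is defined by testing only with the coordinate fields $\zeta\,\partial_i$, the norm of $L^p$ can be replaced by many others, and smooth functions are dense in norm. We determine which of these three features survive in metric measure spaces.

Our main result, Theorem \ref{thm:main}, shows that the first two do. Let $X=X_1\times\dots\times X_N$, with distance $\|(\sfd_1,\dots,\sfd_N)\|$ and the product measure. Let $E$ be a Banach function space, rearrangement invariant if $N\geq2$; for instance $L^p$ with $1\leq p\leq\infty$, an Orlicz space or a Lorentz space. The three definitions of $W^{1,E}$ then agree with a fourth, in which one integrates by parts only against derivations acting on a single factor, and
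$$|\nabla f|=\bigl\|(|\nabla_1f|,\dots,|\nabla_Nf|)\bigr\|_*\qquad\mm\text{-a.e.}$$
The case $N=1$, $E=L^p$ is the equivalence theorem of \cite{DM,AILP1}. Its extension to general $E$ on a single space, suggested in \cite{EB}, is the soft part of our result. The substance is the case $N\geq2$.

For $E=L^p$, $p<\infty$, this solves the \emph{tensorization problem}: a function is Sobolev on the product exactly when its slices are Sobolev with $p$-integrable gradients (Theorem \ref{thm:slices}). The problem goes back to \cite{AGS14}, where $\mathrm{RCD}$ factors are treated. For $p=2$ a positive answer was known when both factors are doubling and support a Poincar\'e inequality \cite{APiS}, when one factor is an interval \cite{GH} or such a PI space \cite{GGN}, and when both are infinitesimally quasi-Hilbertian \cite{ERS2}. For general $p$ it was known when one factor is PI and the other has a $p$-weak differentiable structure \cite{ERS1}. We need none of these assumptions.

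The proof has two steps. A duality argument, in the spirit of \cite{LP}, gives for each variable a Lipschitz approximation of $f$ with the right slope in that variable and no control in the others. These approximations must then be merged. In $\R^N$ one would use a convolution. We use instead the resolvent of a convex energy in one variable. This operator is nonlinear, but its linearizations are doubly stochastic, so it does not increase convex energies in the other variables. The contraction properties of such resolvents are classical \cite{BC}, and heat flows were used for density and tensorization in \cite{AGS13,AGS14}. The new ingredient is Lemma \ref{lem:merge}, which turns these properties into bounds on asymptotic Lipschitz constants.

In Section \ref{sec:bv} we prove the corresponding theorem for $BV$, with sharp bounds for the total variation. In Section \ref{sec:sharp} we show that the third feature fails: on a compact space there is a Sobolev function $f$ with $|\nabla f|=1$ and $|\nabla(f-u)|\geq1$ a.e.\ for every Lipschitz $u$. This answers negatively a question of \cite{EB}, recorded as open in \cite{AILP2}. The same example answers the question of \cite{ERS2} on the density of the algebraic tensor product.

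\section{Sobolev spaces via partial derivations}\label{sec:def}

Let $(X_i,\sfd_i)$, $1\leq i\leq N$, be complete separable metric spaces, and let $\mm_i$ be nonzero nonnegative Borel measures, finite on bounded sets. Fix a norm $\|\cdot\|$ on $\R^N$ that depends only on the absolute values of the coordinates and has $\|e_i\|=1$. The dual norm $\|\cdot\|_*$ has the same properties. Both norms are monotone and lie between the $\ell^\infty$ and $\ell^1$ norms. We set
$$X=\prod_iX_i,\qquad\sfd=\|(\sfd_1,\dots,\sfd_N)\|,\qquad\mm=\bigotimes_i\mm_i.$$
Taking $N=1$ gives an arbitrary metric measure space. When an index $i$ is fixed, $(Y_i,\nn_i)$ is the product of the other factors, and $f^y=f(\cdot,y)$ for $y\in Y_i$. We write $\Lb$ for the bounded Lipschitz functions and $\Lbs$ for those with bounded support.

A \emph{function space} is a Banach space $E\subseteq L^0(\mm)$ with the following properties. If $|u|\leq|v|$ and $v\in E$, then $u\in E$ and $\|u\|_E\leq\|v\|_E$. Bounded functions with bounded support belong to $E$, and elements of $E$ are integrable on bounded sets. We put $E'=\{w:wE\subseteq L^1(\mm)\}$. Every $w\in E'$ acts continuously on $E$. If $E$ is \emph{order continuous}, meaning that $u_n\downarrow0$ a.e.\ implies $\|u_n\|_E\to0$, then $E'$ is the whole dual.

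We call $E$ \emph{rearrangement invariant} if $E=\{f:f^*\in\bar E\}$ and $\|f\|_E=\|f^*\|_{\bar E}$. Here $f^*$ is the decreasing rearrangement and $\bar E$ is a rearrangement invariant Banach function space on $(0,\infty)$. We use this property only through
\begin{equation}\label{eq:ri}
\int_0^\infty f^*w^*\dd s<\infty\qquad\forall f\in E,\ w\in E'.
\end{equation}
For nonatomic $\mm$ see \cite[Chapter 2]{BS}. The general case follows by passing to $X\times[0,1]$, since averaging in the last variable does not increase a rearrangement invariant norm.

\subsection{Partial derivations}

We denote by $\lip_0u(x)=\inf_{r>0}\Lip(u,B_r(x))$ the asymptotic Lipschitz constant. For $1\leq i\leq N$ we define, with $\sup\emptyset=0$,
$$\lip_iu(x)=\inf_{r>0}\,\sup\Bigl\{\frac{|u(x')-u(x'')|}{\sfd(x',x'')}\;:\;x'\neq x''\in B_r(x),\ x'_j=x''_j\ \ \forall j\neq i\Bigr\}.$$
Each $\lip_iu(x)$ is upper semicontinuous in $x$ and is a seminorm in $u$. It does not increase when $u$ is truncated, and $\lip_i(uv)\leq|u|\lip_iv+|v|\lip_iu$. Changing one coordinate at a time gives
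\begin{equation}\label{eq:lip}
\lip_iu\leq\lip_0u\leq\|(\lip_1u,\dots,\lip_Nu)\|_*.
\end{equation}

\begin{definition}
Let $0\leq i\leq N$. An $i$-derivation is a linear map $\bb:\Lbs(X)\to L^0(\mm)$ for which there is $w\in L^0(\mm)$, $w\geq0$, with
$$|\bb(u)|\leq w\lip_iu\quad\mm\text{-a.e.}\qquad\forall u\in\Lbs(X).$$
The least such $w$ is denoted by $|\bb|_i$.
\end{definition}

By locality, $\bb$ extends to functions that are Lipschitz on bounded sets. The Leibniz rule is automatic, so $0$-derivations are exactly the derivations of \cite{DM}:

\begin{lemma}[Chain rule]\label{lem:chain}
If $u=(u_1,\dots,u_k)$ is Lipschitz and $\psi\in C^1(\R^k)$, then $\bb(\psi(u))=\sum_j\partial_j\psi(u)\,\bb(u_j)$.
\end{lemma}

\begin{proof}
Outside a single null set, for all $c\in\mathbb Q^k$,
$$\Bigl|\bb(\psi(u))-\sum_jc_j\bb(u_j)\Bigr|\leq|\bb|_i\lip_0(\psi(u)-c\cdot u)\leq|\bb|_i\sum_j|\partial_j\psi(u)-c_j|\Lip(u_j).$$
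At each remaining point $x$, let $c\to\nabla\psi(u(x))$.
\end{proof}

Suppose that $|\bb|_i$ and $h$ are integrable on bounded sets. We write $\dive\bb=h$ if $\int\bb(u)\dd\mm=-\int hu\dd\mm$ for all $u\in\Lbs$, and we set
$$\Der_i(E')=\{\bb\text{ $i$-derivation}\;:\;|\bb|_i\in E',\ \dive\bb\in E'\}.$$
By the Leibniz rule this is a $\Lb$-module, with $\dive(\rho\bb)=\rho\dive\bb+\bb(\rho)$.

Derivations are produced by the following lemma, whose proof adapts the Hahn--Banach argument of Strassen \cite{St}.

\begin{lemma}\label{lem:hb}
Let $h$ and $w\geq0$ be integrable on bounded sets, and assume that $\int hu\dd\mm\leq\int w\lip_iu\dd\mm$ for all $u\in\Lbs$. Then there is an $i$-derivation $\bb$ with $|\bb|_i\leq w$ and $\dive\bb=-h$.
\end{lemma}

\begin{proof}
Consider the vector space of maps $x\mapsto\omega_x\in\Lbs$ that take finitely many values, each on a Borel set. On this space $P(\omega)=\int w(x)\lip_i(\omega_x)(x)\dd\mm(x)$ is a seminorm. It dominates the functional $u\mapsto\int hu\dd\mm$, defined on the constant maps. Extend this functional to a linear $L$ with $|L|\leq P$.

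For fixed $u$, the set function $A\mapsto L(\chi_Au)$ is additive and is bounded in modulus by $\int_Aw\lip_iu\dd\mm$. It is therefore a measure, with a density $\bb(u)$ satisfying $|\bb(u)|\leq w\lip_iu$. The map $\bb$ is linear, and $A=X$ gives $\dive\bb=-h$.
\end{proof}

\subsection{Definition via partial derivations}

\begin{definition}\label{def:W}
A nonnegative $g\in E$ is an $i$-gradient of $f\in E$ if
\begin{equation}\label{eq:grad}
\Bigl|\int_Xf\dive\bb\dd\mm\Bigr|\leq\int_Xg\,|\bb|_i\dd\mm\qquad\forall\bb\in\Der_i(E').
\end{equation}
We write $f\in W^{1,E}$ if $f$ has a $0$-gradient, and $f\in W^{1,E}_\times$ if $f$ has an $i$-gradient for each $i=1,\dots,N$.
\end{definition}

\begin{remark}[Minimal gradients]\label{rem:min}
Let $g$ be an $i$-gradient of $f$ and $\bb\in\Der_i(E')$. The functional $\rho\mapsto-\int f\dive(\rho\bb)\dd\mm$ on $\Lb$ is bounded by $\int|\rho|g|\bb|_i\dd\mm$. It therefore equals $\int\rho\,\bb(f)\dd\mm$ for a unique $\bb(f)\in L^1$, which is linear in $\bb$ and satisfies $|\bb(f)|\leq g|\bb|_i$. Conversely, this pointwise bound implies \eqref{eq:grad}. So, with $0/0=0$, the function
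\begin{equation}\label{eq:min}
|\nabla_if|=\operatorname*{ess\,sup}_{\bb\in\Der_i(E')}\frac{|\bb(f)|}{|\bb|_i}
\end{equation}
is the least $i$-gradient of $f$. It may depend on $E$. We abbreviate $|\nabla f|=|\nabla_0f|$ and $W^{1,p}=W^{1,L^p}$. For $1<p<\infty$ these are the gradient and the space of \cite{DM}.
\end{remark}

\section{Equivalence of the definitions}\label{sec:eq}

We measure the quality of a Lipschitz approximation by the function
$$\Delta_i(u;f,g)=|u-f|+(\lip_iu-g)^+.$$

\begin{definition}[Relaxed Sobolev space]
A nonnegative $g\in E$ is a relaxed gradient of $f\in E$ if $\inf_{u\in\Lbs}\int w\,\Delta_0(u;f,g)\dd\mm=0$ for every nonnegative $w\in E'$. If such a $g$ exists we write $f\in W_*^{1,E}$.
\end{definition}

For order continuous $E$ this means approximation in the norm of $E$, by Proposition \ref{prop:dual} below. In particular it is the usual notion when $E=L^p$, $p<\infty$. For spaces such as $L^\infty$ the approximation is allowed to depend on $w$.

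\begin{definition}[Weak Sobolev space]
An $E'$-plan is a finite nonnegative Borel measure $\ppi$ on $C([0,1],X)$, concentrated on absolutely continuous curves, such that the marginals $(\mathrm e_0)_\sharp\ppi$, $(\mathrm e_1)_\sharp\ppi$ and the barycenter $A\mapsto\iint_\gamma\chi_A\dd s\dd\ppi$ have densities in $E'$. A nonnegative $g\in E$ is a weak upper gradient of $f\in E$ if
\begin{equation}\label{eq:ug}
|f(\gamma_1)-f(\gamma_0)|\leq\int_\gamma g\dd s\qquad\text{for $\ppi$-a.e. }\gamma,
\end{equation}
for every $E'$-plan $\ppi$. If such a $g$ exists we write $f\in W_w^{1,E}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $E$ be a function space.
\begin{itemize}
\item[(i)] Relaxed gradients, $0$-gradients and weak upper gradients are the same. In particular $W_*^{1,E}=W^{1,E}=W_w^{1,E}$.
\item[(ii)] If $N=1$ or $E$ is rearrangement invariant, these spaces coincide with $W^{1,E}_\times$, and each of their elements satisfies
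\begin{equation}\label{eq:formula}
|\nabla f|=\bigl\|(|\nabla_1f|,\dots,|\nabla_Nf|)\bigr\|_*\qquad\mm\text{-a.e.}
\end{equation}
\item[(iii)] If in (ii) the space $E$ is also order continuous, then for every $f\in W^{1,E}$ there are $u_n\in\Lbs$ with $u_n\to f$ and $\lip_iu_n\to|\nabla_if|$ in $E$ for all $i=0,\dots,N$.
\end{itemize}
\end{theorem}

\subsection{$W_*^{1,E}=W^{1,E}=W_w^{1,E}$}

\begin{proposition}\label{prop:dual}
Let $0\leq i\leq N$ and $f,g\in E$, with $g\geq0$. The following are equivalent:
\begin{itemize}
\item[(a)] $g$ is an $i$-gradient of $f$;
\item[(b)] $\inf_{u\in\Lbs}\int w\,\Delta_i(u;f,g)\dd\mm=0$ for every nonnegative $w\in E'$.
\end{itemize}
If $E$ is order continuous, they are also equivalent to
\begin{itemize}
\item[(c)] $\inf_{u\in\Lbs}\|\Delta_i(u;f,g)\|_E=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Clearly (c) implies (b). To obtain (a) from (b), take $w=|\bb|_i+|\dive\bb|$ and pass to the limit in $|\int u\dive\bb\dd\mm|\leq\int|\bb|_i\lip_iu\dd\mm$.

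Assume (a). To prove (b), equip $E$ with the seminorm $\int w|\cdot|\dd\mm$; to prove (c), equip it with its norm. In both cases every continuous linear functional is given by an element of $E'$. It suffices to show that $(f,g)$ lies in the closure of the convex cone
$$\{(u,G)\in\Lbs\times E\;:\;G\geq\lip_iu\}.$$
Otherwise there are $h,\theta\in E'$ with
$$\int(hu-\theta G)\dd\mm\leq0<\int(hf-\theta g)\dd\mm$$
for all $(u,G)$ in the cone. Taking $u=0$ shows $\theta\geq0$. Taking $G=\lip_iu$, Lemma \ref{lem:hb} gives $\bb\in\Der_i(E')$ with $|\bb|_i\leq\theta$ and $\dive\bb=-h$. This derivation violates \eqref{eq:grad}.
\end{proof}

To compare with plans we use the case $p=1$ of \cite[Theorem 7.1]{AILP1}, which rests on \cite{EB}. We need it in the following form.

\medskip
\noindent\emph{Let $\mu$ be a Borel measure on $X$, finite on bounded sets, and let $f,g\in L^1(\mu)$, $g\geq0$. Suppose that \eqref{eq:ug} holds for every probability $\ppi$ that is concentrated on equi-Lipschitz curves and has $(\mathrm e_t)_\sharp\ppi\leq C(\ppi)\mu$ for all $t$. Then $\inf_{u\in\Lbs}\int\Delta_0(u;f,g)\dd\mu=0$.}

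\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Relaxed gradients and $0$-gradients agree by Proposition \ref{prop:dual}. If $\mu=w\mm$ with $0\leq w\in E'$, the plans in the result just quoted are $E'$-plans. Hence weak upper gradients are relaxed gradients.

Conversely, let $\ppi$ be an $E'$-plan and let $w$ be the sum of its three densities. Since $\lip_0u$ is an upper gradient of $u\in\Lbs$,
$$\int\Bigl(|f(\gamma_1)-f(\gamma_0)|-\int_\gamma g\dd s\Bigr)^+\dd\ppi\leq\int w\,\Delta_0(u;f,g)\dd\mm.$$
If $g$ is a relaxed gradient, the right-hand side is arbitrarily small.
\end{proof}

\subsection{$W^{1,E}\subseteq W^{1,E}_\times$}\label{ss:easy}

\begin{lemma}\label{lem:sum}
Let $\bb_i\in\Der_i(E')$ for $1\leq i\leq N$. Then $\bb=\sum_i\bb_i$ belongs to $\Der_0(E')$, and $|\bb|_0\leq H:=\|(|\bb_1|_1,\dots,|\bb_N|_N)\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:lip} only the bound needs a proof. Let $u$ be $1$-Lipschitz, let $(z^k)$ be dense in $X$, and put $r_{ik}(x)=\sfd_i(x_i,z^k_i)$. Since $\bb_j(r_{ik})=0$ for $j\neq i$, we have $|\bb(r_{ik})|\leq|\bb_i|_i$. The function
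$$\R^{N\times n}\ni\xi\longmapsto\min_{k\leq n}\bigl(u(z^k)+\|(\xi_{1k},\dots,\xi_{Nk})\|\bigr)$$
is $1$-Lipschitz for the norm $\max_k\|(\xi_{1k},\dots,\xi_{Nk})\|$. So is a mollification $\psi_n$ of it, which we choose within uniform distance $1/n$. By Lemma \ref{lem:chain}, the function $u_n=\psi_n((r_{ik}))$ satisfies $|\bb(u_n)|\leq H$. Moreover $u_n\to u$ pointwise, and boundedly on bounded sets. For $\rho\in\Lbs$ we get
$$\int\rho\,\bb(u_n)\dd\mm=-\int u_n\dive(\rho\bb)\dd\mm\longrightarrow\int\rho\,\bb(u)\dd\mm.$$
Thus $|\bb(u)|\leq H\Lip(u)$ for every Lipschitz $u$. Applying this to a McShane extension of $u|_B$ gives $|\bb(u)|\leq H\Lip(u,B)$ a.e.\ on any open ball $B$. We conclude by letting $B$ vary in a countable base.
\end{proof}

Let $f\in W^{1,E}$. By \eqref{eq:lip}, $|\nabla f|$ is an $i$-gradient for each $i$, so $f\in W^{1,E}_\times$. Given $\bb_i\in\Der_i(E')$, the lemma yields
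$$\sum_it_i\bb_i(f)\leq|\nabla f|\,\bigl\|(t_1|\bb_1|_1,\dots,t_N|\bb_N|_N)\bigr\|\quad\text{a.e., for all }t\in\mathbb Q^N.$$
Hence the vector with entries $|\bb_i(f)|/|\bb_i|_i$ has dual norm at most $|\nabla f|$. The $\bb_i$ can be chosen independently of each other, so \eqref{eq:min} gives the inequality $\geq$ in \eqref{eq:formula}.

\subsection{Merging Lipschitz approximations}

In this subsection the measures $\mm_i$ are finite, and $\Phi:[0,\infty)\to[0,\infty)$ is convex and nondecreasing with $\Phi(0)=0$. The next lemma produces a function that behaves like $\bar v$ in one variable and like $v$ in all the others.

\begin{lemma}\label{lem:merge}
Let $v,\bar v\in\Lb(X)$ be bounded in modulus by $M$, let $\lambda,\ep>0$ and $1\leq i\leq N$. Then there is $u\in\Lb(X)$ with $|u|\leq M$ and
\begin{align}
\int\bigl(\Phi(\lip_iu)+\lambda|u-v|^2\bigr)\dd\mm&\leq\int\bigl(\Phi(\lip_i\bar v)+\lambda|\bar v-v|^2\bigr)\dd\mm+\ep,\label{eq:m1}\\
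\int\Phi(\lip_ju)\dd\mm&\leq\int\Phi(\lip_jv)\dd\mm\qquad\text{for }1\leq j\leq N,\ j\neq i.\label{eq:m2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $i=1$ and that all the measures are probabilities. Points of $X$ are written $(x,y)\in X_1\times Y_1$. Fix $\delta\in(0,1)$.

\textbf{Step 1: a variational problem in $\R^n$.} The function $e(y)=\int\Phi(\lip_1\bar v(x,y))\dd\mm_1(x)$ is bounded and Borel. Choose disjoint nonempty Borel sets $B_1,\dots,B_n\subseteq Y_1$ of diameter at most $\delta$, on each of which $e$ oscillates by at most $\delta$, with $\nn_1(Y_1\setminus\bigcup_kB_k)\leq\delta$. Pick $y_k\in B_k$ and set $\phi_k=\bar v^{y_k}$ and $\phi=(\phi_1,\dots,\phi_n):X_1\to\R^n$. Let $\ell_k$ be the asymptotic Lipschitz constant of $\phi_k$ on $X_1$, so that $\ell_k\leq\lip_1\bar v(\cdot,y_k)$. Put $L=\delta^{-1}\sum_k\Lip(\phi_k)$.

Let $\tilde\Phi\leq\Phi$ be convex, nondecreasing, Lipschitz and equal to $\Phi$ on $[0,LM]$. Define
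$$F_0(x,\xi)=\tilde\Phi\Bigl(\sum_k\ell_k(x)|\xi_k|\Bigr),\qquad\xi\in\R^n.$$
This function is even, convex and Lipschitz in $\xi$, uniformly in $x$. Mollify it in $\xi$ with an even kernel at a sufficiently small scale, and add $\delta|\xi|^2$. The resulting $F$ is even and smooth in $\xi$, has bounded third derivatives in $\xi$, and for some constant $K$ satisfies
$$F_0\leq F\leq F_0+\delta(1+|\xi|^2),\qquad2\delta I\leq D^2_\xi F\leq KI.$$

Let $\Gamma$ be the centred Gaussian density on $\R^n$ with covariance $\delta^2I$; note that $\|\partial_k\Gamma\|_{L^1}\leq\delta^{-1}$. Consider the probability measure
$$\mathrm d\nu(x,z)=\Gamma(z-\phi(x))\dd z\dd\mm_1(x)\qquad\text{on }X_1\times\R^n.$$
Its marginal on $\R^n$ has a positive continuous density. Therefore the functions $U\in H^1_{\rm loc}(\R^n)$ with $U,|\nabla U|\in L^2(\nu)$ form a Hilbert space $\HH$. For $a\in L^2(\mm_1)$, let $U_a\in\HH$ be the minimizer of the continuous, strictly convex and coercive functional
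$$J_a(U)=\int\bigl(F(x,\nabla U(z))+\lambda|U(z)-a(x)|^2\bigr)\dd\nu.$$
Since $F$ is even, $U_0=0$. We define
$$\psi_y=U_{v^y}*\Gamma,\qquad u(x,y)=\psi_y(\phi(x)).$$
The next step shows in particular that $U_{v^y}$ is bounded, so that the convolution makes sense.

\textbf{Step 2: dependence on the datum.} Let $A(x,z)$ be a measurable symmetric matrix field with $2\delta I\leq A\leq KI$. For $c\in L^2(\mm_1)$, let $V=S_Ac\in\HH$ be the solution of
\begin{equation}\label{eq:lin}
\int\bigl(A\nabla V\cdot\nabla T+2\lambda VT\bigr)\dd\nu=2\lambda\int c(x)T(z)\dd\nu\qquad\forall T\in\HH.
\end{equation}
The linear operators $S_A:L^2(\mm_1)\to\HH$ are bounded uniformly in $A$, and $S_A1=1$. Testing with $T=V^-$ shows that $c\geq0$ implies $S_Ac\geq0$. Testing with $T=1$ gives $\int S_Ac\dd\nu=\int c\dd\mm_1$. Subtracting two instances of \eqref{eq:lin} gives
\begin{equation}\label{eq:stab}
\|S_{A'}c-S_Ac\|_{\HH}\leq C(\delta,\lambda)\,\|(A'-A)\nabla S_Ac\|_{L^2(\nu)}.
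\end{equation}

Subtracting the Euler--Lagrange equations of $J_a$ and $J_{a'}$, we find
\begin{equation}\label{eq:diff}
U_a-U_{a'}=S_{A[a,a']}(a-a'),\qquad A[a,a']=\int_0^1D^2_\xi F\bigl(x,s\nabla U_a+(1-s)\nabla U_{a'}\bigr)\dd s.
\end{equation}
So $a\mapsto U_a$ is Lipschitz from $L^2(\mm_1)$ to $\HH$, and $\|U_a-U_{a'}\|_\infty\leq\|a-a'\|_\infty$. It follows that $|U_{v^y}|\leq M$, and that $A[a,a']\in L^2(\nu)$ depends continuously on $(a,a')$.

For bounded Borel $c$ put $P_Ac=(S_Ac*\Gamma)\circ\phi$. The operator $P_A$ is linear and positive, and
\begin{equation}\label{eq:markov}
P_A1=1,\qquad\int P_Ac\dd\mm_1=\int c\dd\mm_1,\qquad\Lip(P_Ac)\leq L\|c\|_\infty.
\end{equation}
By \eqref{eq:diff},
\begin{equation}\label{eq:incr}
u^{y'}-u^{y''}=P_{A[v^{y'},v^{y''}]}\bigl(v^{y'}-v^{y''}\bigr).
\end{equation}
Thus $u$ is $\Lip(v)$-Lipschitz in $y$. It is also bounded by $M$ and $LM$-Lipschitz in $x$, so $u\in\Lb(X)$.

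\textbf{Step 3: proof of \eqref{eq:m1}.} The map $y\mapsto U_{v^y}\in L^\infty$ is continuous, so $\nabla\psi_y(z)$ is jointly continuous in $(z,y)$. Therefore
$$\lip_1u(x,y)\leq\sum_k\ell_k(x)\,|\partial_k\psi_y(\phi(x))|\leq LM.$$
Fix $y$ and write $U=U_{v^y}$. For $\mm_1$-a.e.\ $x$ the function $U\,\Gamma(\cdot-\phi(x))$ belongs to $W^{1,1}(\R^n)$, and then $\nabla\psi_y(\phi(x))=\int\nabla U(z)\Gamma(z-\phi(x))\dd z$. Jensen's inequality, applied to $F_0(x,\cdot)$ and to the square, gives
$$\int\bigl(\Phi(\lip_1u(\cdot,y))+\lambda|u^y-v^y|^2\bigr)\dd\mm_1\leq J_{v^y}(U)=\min_{\HH}J_{v^y}.$$
If $y\in B_k$, the competitor $z\mapsto z_k$ bounds this minimum by
$$\int\bigl(\Phi(\ell_k)+\lambda|\phi_k-v^y|^2\bigr)\dd\mm_1+2\delta+\lambda\delta^2\leq e(y)+\lambda\int|\bar v^y-v^y|^2\dd\mm_1+C\delta,$$
where $C$ depends only on $\lambda$, $M$ and $\Lip(\bar v)$. The remaining $y$ form a set of measure at most $\delta$, and for them the competitor $0$ gives the bound $\delta+\lambda M^2$. Integrating in $y$ proves \eqref{eq:m1} when $\delta$ is small.

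\textbf{Step 4: proof of \eqref{eq:m2}.} Fix $j\geq2$ and $y\in Y_1$, and let $A=A[v^y,v^y]$. We claim that
\begin{equation}\label{eq:claim}
\lip_ju(x,y)\leq P_A\bigl(\lip_jv(\cdot,y)\bigr)(x)\qquad\forall x\in X_1.
\end{equation}
Let $c_r$ be the pointwise supremum of the functions $|v^{y'}-v^{y''}|/\sfd(y',y'')$, over all distinct $y',y''\in B_r(y)$ that differ only in the $j$-th coordinate. It is bounded and lower semicontinuous on $X_1$. As $r\downarrow0$ it decreases to a function $c_0\leq\lip_jv(\cdot,y)$.

We may suppose that $\lip_ju(x,y)>0$. Choose $x_h\to x$ and $y'_h,y''_h\to y$, differing only in the $j$-th coordinate, whose difference quotients converge to $\lip_ju(x,y)$. Put $A_h=A[v^{y'_h},v^{y''_h}]$. By \eqref{eq:incr} and positivity, for each $r>0$ and all large $h$,
$$\frac{|u(x_h,y'_h)-u(x_h,y''_h)|}{\sfd(y'_h,y''_h)}\leq P_{A_h}c_r(x_h).$$
The fields $A_h$ are uniformly bounded and converge to $A$ in $\nu$-measure. By \eqref{eq:stab}, $S_{A_h}c_r\to S_Ac_r$ in $\HH$. These functions are uniformly bounded, so their convolutions with $\Gamma$ converge pointwise. With the Lipschitz bound in \eqref{eq:markov}, this gives $P_{A_h}c_r(x_h)\to P_Ac_r(x)$. In the same way $P_Ac_r(x)\to P_Ac_0(x)$ as $r\downarrow0$, and \eqref{eq:claim} follows.

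Since $P_A$ is positive and $P_A1=1$, we have $\Phi(P_Ac)\leq P_A(\Phi(c))$ for bounded $c\geq0$. Apply this in \eqref{eq:claim}, integrate in $x$ using \eqref{eq:markov}, and then integrate in $y$.
\end{proof}

\begin{corollary}\label{cor:merge}
Suppose that for each $i=1,\dots,N$ there are $v^i_n\in\Lb$ with
$$|v_n^i|\leq M,\qquad v^i_n\to f\text{ in measure},\qquad\limsup_n\int\Phi(\lip_iv^i_n)\dd\mm\leq\alpha_i<\infty.$$
Then a single sequence $(u_n)\subseteq\Lb$ has these properties for all $i$.
\end{corollary}

\begin{proof}
Suppose that $(v_n)$ works for all indices less than $i$. Choose $\lambda_n\to\infty$ with $\lambda_n\|v_n-v^i_n\|_{L^2}^2\to0$. Lemma \ref{lem:merge}, with $v=v_n$, $\bar v=v^i_n$, $\lambda=\lambda_n$ and $\ep=1/n$, gives a sequence that works for all indices up to $i$.
\end{proof}

\subsection{$W^{1,E}_\times\subseteq W^{1,E}_*$}

\begin{proposition}\label{prop:hard}
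Let $E$ be rearrangement invariant, and let $g_i$ be an $i$-gradient of $f\in E$ for $1\leq i\leq N$. Then, for every nonnegative $w\in E'$,
$$\inf_{u\in\Lbs}\sum_{i=1}^N\int w\,\Delta_i(u;f,g_i)\dd\mm=0.$$
\end{proposition}

\begin{proof}
\textbf{Step 1: reductions.} By Proposition \ref{prop:dual}(b), $g_i$ is also an $i$-gradient of each truncation of $f$. The truncations converge to $f$ in $L^1(w\mm)$, so we may assume $|f|\leq M$.

Take an open ball $B$ for which $\int_{X\setminus B}w|f|\dd\mm$ is as small as we wish. Take a $1$-Lipschitz $\eta\in\Lbs$ with $0\leq\eta\leq1$ and $\eta=1$ on $B$. Let $Q$ be a product of balls of positive measure that contains the support of $\eta$. For $u\in\Lb$,
\begin{equation}\label{eq:cut}
\lip_i(\eta u)\leq\chi_Q\lip_iu+\chi_{Q\setminus B}|u|,
\end{equation}
and hence $\Delta_i(\eta u;f,g_i)\leq2\chi_Q\Delta_i(u;f,g_i)+2\chi_{X\setminus B}|f|$. It is thus enough to make $\sum_i\int_Qw\,\Delta_i(u;f,g_i)\dd\mm$ small with $u\in\Lb$.

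Replace $w$ by $(1+w)\chi_Q\in E'$ and put $\Omega(s)=\int_0^sw^*$. This function is continuous, concave and nondecreasing, and it vanishes only at $0$. Let $\Lambda$ be the Lorentz space over the product measure $\mm|_Q$ with norm
$$\|h\|_\Lambda=\int_0^\infty h^*w^*\dd s=\int_0^\infty\Omega\bigl(\mm|_Q(|h|>t)\bigr)\dd t.$$
It is an order continuous function space, and $\|h\|_\Lambda\geq\int_Qw|h|\dd\mm\geq\int_Q|h|\dd\mm$.

By \eqref{eq:ri}, the restrictions to $Q$ of elements of $E$ belong to $\Lambda$. After extension by zero we therefore have $\Lambda'\subseteq E'$ and $\Der_i(\Lambda')\subseteq\Der_i(E')$, with the same divergences. So $g_i$ is an $i$-gradient of $f$ relative to $\mm|_Q$ and $\Lambda$.

From now on we write $\mm$ for $\mm|_Q$. We also replace $g_i$ by the \emph{least} $i$-gradient relative to $\Lambda$, which only increases $\Delta_i$. It remains to make $\sum_i\|\Delta_i(u;f,g_i)\|_\Lambda$ small.

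\textbf{Step 2: choice of $\Phi$.} Proposition \ref{prop:dual}(c) and a truncation give $v^i_n\in\Lbs$ with $|v^i_n|\leq M$ and $\sum_{i,n}\|\Delta_i(v^i_n;f,g_i)\|_\Lambda<\infty$. The function
$$G=\sum_ig_i+\sum_{i,n}\Delta_i(v^i_n;f,g_i)\in\Lambda$$
dominates all the $\lip_iv^i_n$. We now place $G$ in an Orlicz class contained in $\Lambda$, an idea that goes back to Lorentz \cite{Lo}.

Since $\Omega$ is subadditive and $\Omega(0+)=0$, there is a positive nonincreasing function $\mu$ on $[0,\infty)$ with $\mu(t)\geq\mm(G>t)$ and $\int_0^\infty\Omega(\mu)\dd t<\infty$. Choose a positive nondecreasing function $\theta$, tending to infinity, with $\int_0^\infty\theta\,\Omega(\mu)\dd t<\infty$. Set
$$\Phi(t)=\int_0^t\theta(s)\frac{\Omega(\mu(s))}{\mu(s)}\dd s.$$
The ratio $\Omega(s)/s$ is nonincreasing, so $\Phi$ is convex. It is strictly increasing, and $\int\Phi(G)\dd\mm\leq\int_0^\infty\theta\,\Omega(\mu)\dd t<\infty$. Moreover $\Omega(s)\leq\Omega(\mu(t))+s\,\Omega(\mu(t))/\mu(t)$ for all $s,t\geq0$. For $h\geq0$ and $k\geq0$ this gives
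\begin{equation}\label{eq:tail}
\|(h-k)^+\|_\Lambda=\int_k^\infty\Omega(\mm(h>t))\dd t\leq\int_k^\infty\Omega(\mu)\dd t+\frac1{\theta(k)}\int\Phi(h)\dd\mm.
\end{equation}

\textbf{Step 3: conclusion.} By dominated convergence, $\limsup_n\int\Phi(\lip_iv^i_n)\dd\mm\leq\int\Phi(g_i)\dd\mm$. Corollary \ref{cor:merge} gives uniformly bounded $u_n\in\Lb$ that converge to $f$ in measure, hence in $\Lambda$, and such that $h^i_n=\lip_iu_n$ satisfies
$$\limsup_n\int\Phi(h^i_n)\dd\mm\leq\int\Phi(g_i)\dd\mm<\infty\qquad\text{for }1\leq i\leq N.$$
For $\zeta\in\Lambda'$ and a Borel set $D$ we have
$$\int_D|\zeta|h^i_n\dd\mm\leq k\int_D|\zeta|\dd\mm+C_\zeta\|(h^i_n-k)^+\|_\Lambda.$$
By \eqref{eq:tail}, the sequence $(\zeta h^i_n)_n$ is therefore uniformly integrable. Taking $\zeta=1$, we may assume that $h^i_n\rightharpoonup h^i$ weakly in $L^1$. By convexity $\int\Phi(h^i)\dd\mm\leq\int\Phi(g_i)\dd\mm$, so $h^i\in\Lambda$ by \eqref{eq:tail}. Truncating a general $\zeta\in\Lambda'$ and using uniform integrability, we see that $h^i_n\rightharpoonup h^i$ weakly in $\Lambda$.

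The measure has bounded support, so $|\int u_n\dive\bb\dd\mm|\leq\int h^i_n|\bb|_i\dd\mm$ for all $\bb\in\Der_i(\Lambda')$. In the limit, $h^i$ is an $i$-gradient of $f$, and minimality gives $h^i\geq g_i$. Since $\Phi$ is strictly increasing, $h^i=g_i$.

By Mazur's lemma, suitable convex combinations of the vectors $(u_n,h^1_n,\dots,h^N_n)$ converge to $(f,g_1,\dots,g_N)$ in $\Lambda^{N+1}$. As each $\lip_i$ is convex, the corresponding combinations $\tilde u_n$ of the $u_n$ satisfy $\|\Delta_i(\tilde u_n;f,g_i)\|_\Lambda\to0$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii) and (iii)]
For $N=1$, the conclusion of Proposition \ref{prop:hard} holds for every $E$ by Proposition \ref{prop:dual}. Let $f\in W^{1,E}_\times$, put $g_i=|\nabla_if|$ for $i\geq1$, and put $g_0=\|(g_1,\dots,g_N)\|_*$. By \eqref{eq:lip},
$$\Delta_0(u;f,g_0)\leq\sum_{i=1}^N\Delta_i(u;f,g_i).$$
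So $g_0$ is a relaxed gradient. Together with (i) and Subsection \ref{ss:easy}, this proves (ii).

Let $E$ be order continuous. Proposition \ref{prop:hard} shows that $(f,g_1,\dots,g_N)$ lies in the weak closure, hence in the norm closure, of the convex set
$$\{(u,G_1,\dots,G_N)\in\Lbs\times E^N\;:\;G_i\geq\lip_iu\}.$$
Thus there are $u_n\in\Lbs$ with $\|\Delta_i(u_n;f,g_i)\|_E\to0$ for $i=0,\dots,N$.

Fix $i$ and write $\min\{\lip_iu_n,g_i\}=\tau_ng_i$, with $0\leq\tau_n\leq1$ and $\tau_n=1$ on $\{g_i=0\}$. If $\tau$ is a weak$^*$ limit point of $(\tau_n)$ in $L^\infty$, then $\tau g_i$ is an $i$-gradient of $f$, so $\tau=1$. Hence $\tau_n\to1$ in $L^1$ on bounded sets, and a.e.\ along a subsequence. Order continuity gives $\|(1-\tau_n)g_i\|_E\to0$ along it, which proves (iii).
\end{proof}

\subsection{Tensorization of $W^{1,p}$}

Let $1\leq p<\infty$ and $f\in L^p(\mm)$. We first check that the gradients of the slices depend measurably on $y$. The pairs $(\varphi,g)$ in which $g$ is a $0$-gradient of $\varphi$ on $X_i$ form a closed subset of $L^p(\mm_i)^2$. By projection, the sets $W^{1,p}(X_i)$ and $\{\varphi:\int_A|\nabla\varphi|\dd\mm_i<c\}$, for $A$ bounded and Borel, are Souslin. So $y\mapsto|\nabla f^y|\in L^p(\mm_i)$ is $\nn_i$-measurable on its measurable domain, and it has a jointly measurable representative.

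By separability we can fix $\varphi_k\in\Lbs(X_i)$ such that the pairs $(\varphi_k,\lip_0\varphi_k)$ are dense, for the norm of $L^p(\mm_i)^2$, among all pairs $(\varphi,\lip_0\varphi)$ with $\varphi\in\Lbs(X_i)$.

\begin{lemma}\label{lem:glue}
Let $k:Y_i\to\mathbb N$ be measurable. If $v(x,y)=\varphi_{k(y)}(x)$ and $G(x,y)=\lip_0\varphi_{k(y)}(x)$ belong to $L^p(\mm)$, then $\inf_{u\in\Lbs(X)}\|\Delta_i(u;v,G)\|_{L^p}=0$.
\end{lemma}

\begin{proof}
Up to a small error in $L^p$, we can replace $v$ and $G$ by $\sum_{j\leq n}\chi_{B_j}\varphi_j$ and $\sum_{j\leq n}\chi_{B_j}\lip_0\varphi_j$, where $B_j\subseteq\{k=j\}$ is bounded. Take nonnegative $\eta_j\in\Lbs(Y_i)$ close to $\chi_{B_j}$ in $L^p(\nn_i)$. Then $u=\sum_j\eta_j\varphi_j$ is as required, because $\lip_iu\leq\sum_j\eta_j\lip_0\varphi_j$.
\end{proof}

\begin{theorem}\label{thm:slices}
Let $1\leq p<\infty$ and $f\in L^p(\mm)$. Then $f\in W^{1,p}(X)$ if and only if, for every $i=1,\dots,N$,
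$$f^y\in W^{1,p}(X_i)\text{ for $\nn_i$-a.e. }y\qquad\text{and}\qquad\int_{Y_i}\int_{X_i}|\nabla f^y|^p\dd\mm_i\dd\nn_i<\infty.$$
In this case \eqref{eq:formula} holds, with $|\nabla_if|(\cdot,y)=|\nabla f^y|$ for $\nn_i$-a.e.\ $y$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} it suffices to show that $g\in L^p(\mm)$ is an $i$-gradient of $f$ if and only if $g^y$ is a $0$-gradient of $f^y$ for a.e.\ $y$. We use Proposition \ref{prop:dual}(c), both on $X$ and on $X_i$.

If $\sum_n\|\Delta_i(u_n;f,g)\|_{L^p}^p<\infty$, then by Fubini's theorem $\Delta_0(u_n^y;f^y,g^y)\to0$ in $L^p(\mm_i)$ for a.e.\ $y$. This is one implication. For the other, take a positive $\beta\in L^p(\nn_i)$ of small norm. Let $k(y)$ be the first $k$ with $\|\Delta_0(\varphi_k;f^y,g^y)\|_{L^p(\mm_i)}<\beta(y)$, and apply Lemma \ref{lem:glue}.
\end{proof}

\section{$BV$ space via partial derivations}\label{sec:bv}

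We recall the description of $BV$ by relaxation, which is equivalent to those by derivations and by plans \cite{ADM,DM,APS}. A function $f\in L^1$ belongs to $BV$ if and only if there are $u_n\in\Lbs$ with $u_n\to f$ in $L^1$ and $\sup_n\int\lip_0u_n\dd\mm<\infty$. Every such sequence satisfies
\begin{equation}\label{eq:bv}
|Df|(A)\leq\liminf_n\int_A\lip_0u_n\dd\mm\qquad\text{for $A$ open},
\end{equation}
and for one of them $(\lip_0u_n)\mm\rightharpoonup|Df|$ in duality with $C_b$. For open $A$ the map $f\mapsto|Df|(A)$ is $L^1$-lower semicontinuous. We set $|Df|(X)=\infty$ if $f\notin BV$.

By lower semicontinuity, the total variations of the slices of $f\in L^1(\mm)$ depend measurably on $y$. When $\int|Df^y|(X_i)\dd\nn_i<\infty$ we can therefore define the finite measure
$$|D_if|(A)=\int_{Y_i}|Df^y|(\{x:(x,y)\in A\})\dd\nn_i(y).$$
For measures $\mu_i=\rho_i\mu$, we write $\|(\mu_1,\dots,\mu_N)\|_*$ for the measure $\|(\rho_1,\dots,\rho_N)\|_*\,\mu$.

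\begin{theorem}\label{thm:bv}
For $f\in L^1(\mm)$ and $1\leq i\leq N$,
\begin{equation}\label{eq:Vi}
\sup\Bigl\{\int f\dive\bb\dd\mm\;:\;\bb\in\Der_i(L^\infty),\ |\bb|_i\leq1\Bigr\}=\int_{Y_i}|Df^y|(X_i)\dd\nn_i.
\end{equation}
Moreover $f\in BV(X)$ if and only if these $N$ quantities are finite. In that case
\begin{equation}\label{eq:bvbounds}
\bigl\|(|D_1f|,\dots,|D_Nf|)\bigr\|_*\leq|Df|\leq|D_1f|+\dots+|D_Nf|.
\end{equation}
In particular $|Df|=\sum_i|D_if|$ for the distance $\max_i\sfd_i$.
\end{theorem}

\begin{proof}
Let $R_i(f)$ be the infimum of $\liminf_n\int\lip_iu_n\dd\mm$ over all sequences $u_n\in\Lbs$ converging to $f$ in $L^1$. The functional $R_i$ is sublinear and lower semicontinuous. It is thus the supremum of the functionals $f\mapsto\int hf\dd\mm$, $h\in L^\infty$, that lie below it. By Lemma \ref{lem:hb}, these $h$ are exactly the divergences of the derivations in \eqref{eq:Vi}. So $R_i(f)$ is the left-hand side of \eqref{eq:Vi}.

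Let $u_n\in\Lbs$ converge to $f$ in $L^1$. Every subsequence has a further subsequence with $u_n^y\to f^y$ in $L^1(\mm_i)$ for a.e.\ $y$. By \eqref{eq:bv} on $X_i$ and Fatou's lemma, the right-hand side of \eqref{eq:Vi} is at most $R_i(f)$. When it is finite, the same argument gives
\begin{equation}\label{eq:lsc}
|D_if|(A)\leq\liminf_n\int_A\lip_iu_n\dd\mm\qquad\text{for $A$ open}.
\end{equation}
For the opposite inequality, take a positive $\beta\in L^1(\nn_i)$ of small norm. Let $k(y)$ be the first $k$ with
$$\|\varphi_k-f^y\|_{L^1(\mm_i)}<\beta(y),\qquad\int\lip_0\varphi_k\dd\mm_i<|Df^y|(X_i)+\beta(y),$$
and apply Lemma \ref{lem:glue} with $p=1$. This proves \eqref{eq:Vi}.

If $f\in BV$, all the $R_i(f)$ are finite by \eqref{eq:lip}. Conversely, suppose that they are finite. A truncation $f_M$ of $f$ satisfies $R_i(f_M)\leq R_i(f)$. With $B$, $\eta$ and $Q$ as in \eqref{eq:cut}, apply Corollary \ref{cor:merge} to $f_M$, the measure $\mm|_Q$ and $\Phi(t)=t$, and multiply the resulting functions by $\eta$. Letting $B\uparrow X$ and $M\to\infty$, a diagonal argument gives $u_n\in\Lbs$ with
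$$u_n\to f\text{ in }L^1,\qquad\limsup_n\int\lip_iu_n\dd\mm\leq|D_if|(X)\quad\text{for all }i.$$
By \eqref{eq:lsc}, $(\lip_iu_n)\mm\rightharpoonup|D_if|$ in duality with $C_b$. Since $\lip_0u_n\leq\sum_{i\geq1}\lip_iu_n$, we get $f\in BV$, and \eqref{eq:bv} gives the upper bound in \eqref{eq:bvbounds}.

For the lower bound, take $u_n\in\Lbs$ with $u_n\to f$ in $L^1$ and $(\lip_0u_n)\mm\rightharpoonup|Df|$. Theorem \ref{thm:main}, with $E=L^1$, gives $\tilde u_n\in\Lbs$ with
$$\|\tilde u_n-u_n\|_{L^1}+\sum_i\bigl\|\lip_i\tilde u_n-|\nabla_iu_n|\bigr\|_{L^1}\to0.$$
If $t\in[0,\infty)^N$ and $\|t\|\leq1$, then $\sum_it_i|\nabla_iu_n|\leq|\nabla u_n|\leq\lip_0u_n$ by \eqref{eq:formula}. Applying \eqref{eq:lsc} to $\tilde u_n$, we obtain for every nonnegative $\zeta\in C_b(X)$
$$\sum_it_i\int\zeta\dd|D_if|\leq\liminf_n\int\zeta\sum_it_i\lip_i\tilde u_n\dd\mm\leq\int\zeta\dd|Df|.$$
So $\sum_it_i|D_if|\leq|Df|$, and we conclude by using a countable dense set of vectors $t$.
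\end{proof}

\begin{remark}[Both bounds are sharp]
The lower bound in \eqref{eq:bvbounds} is an equality for smooth functions on $\R^N$. Nevertheless, for $N=2$ the analogue of \eqref{eq:formula} fails in $BV$ for every norm other than $\ell^\infty$. We use a weight of the kind considered in \cite{HKLL}.

Let $K\subseteq(0,1)$ be compact, nowhere dense and of positive measure, and put $\omega=1+\chi_K$. Let $X_i=[0,1]$, $\mm_i=\omega\mathcal L^1$ and $f=x_1+x_2$. The identity of $[0,1]$ is a uniform limit of nondecreasing $C^1$ functions whose derivatives vanish on $K$. Hence $|Df^y|\leq\mathcal L^1$, and $|D_if|\leq2\mathcal L^2$ on $K\times K$.

The field $\beta=2(\chi_K(x_2),\chi_K(x_1))$ is divergence free and satisfies $\|\beta\|\leq\omega(x_1)\omega(x_2)$. So $-\int u\,\beta\cdot\nabla\zeta\dd x\leq\int\zeta\lip_0u\dd\mm$ for Lipschitz $u$ and $0\leq\zeta\in C^1_c((0,1)^2)$. In the limit, $|Df|\geq(\beta\cdot\nabla f)\mathcal L^2$, which equals $4\mathcal L^2$ on $K\times K$. On this set we conclude that $|D_if|=2\mathcal L^2$ and $|Df|=|D_1f|+|D_2f|$. The lower bound is strict there unless $\|(1,1)\|_*=2$, that is, unless $\|\cdot\|$ is the $\ell^\infty$ norm.
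\end{remark}

\section{Sharpness of the equivalence theorem}\label{sec:sharp}

\subsection{Failure of strong density}

One would like to improve Theorem \ref{thm:main}(iii) to $|\nabla(f-u_n)|\to0$. For $E=L^p$, $p<\infty$, this is possible when $p>1$ and $W^{1,p}$ is reflexive \cite{ACDM,AILP1}, and when $X$ has finite Hausdorff dimension \cite{ES}. In general it is not. Like the non-reflexive example of \cite{ACDM}, our examples are built on an infinite-dimensional cube.

Let $X_1=\prod_{n\geq1}[0,2^{-n}]$ and $X_2=\{-1,1\}^{\mathbb N}$, with distances
$$\sfd_1(t,t')=\sum_n|t_n-t'_n|,\qquad\sfd_2(\sigma,\sigma')=\sum_n4^{-n}|\sigma_n-\sigma'_n|.$$
Both spaces are compact. Let $\mm_1$ and $\mm_2$ be the products of the uniform probabilities.

\begin{theorem}\label{thm:counter}
Let $1\leq p\leq\infty$. The continuous function $f(t,\sigma)=\sum_n\sigma_nt_n$ belongs to $W^{1,p}(X_1\times X_2)$ and has $|\nabla f|=1$. However,
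$$|\nabla(f-u)|\geq1\qquad\mm\text{-a.e.}$$
whenever $u$ is Lipschitz or belongs to the algebraic tensor product $W^{1,p}(X_1)\otimes W^{1,p}(X_2)$.
\end{theorem}

\begin{proof}
Each $\sigma_n$ is locally constant, so the partial sums of $f$ are Lipschitz with $\lip_0\leq1$. They converge uniformly. Hence $f\in W^{1,p}$ and $|\nabla f|\leq1$.

Fix $\kappa\in C^1_c(0,1)$ with $0\leq\kappa\leq1$. Let $A=A_1\times A_2$, where $A_1$ and $A_2$ are Borel sets depending on finitely many coordinates. For $n$ so large that $A$ does not depend on $t_n$ or $\sigma_n$, define
$$\bb_n(u)=\chi_A\,\sigma_n\,\kappa(2^nt_n)\,\frac{\partial u}{\partial t_n}.$$
This is a derivation with $|\bb_n|_0\leq\chi_A$ and $\dive\bb_n=\chi_A\sigma_n2^n\kappa'(2^nt_n)$. Integrating by parts in $t_n$,
$$-\int f\dive\bb_n\dd\mm=\mm(A)\int_0^1\kappa\dd s.$$

We claim that $\int u\dive\bb_n\dd\mm\to0$ for every $u$ as in the statement. Changing the sign of $\sigma_n$ preserves $\mm$, changes the sign of $\dive\bb_n$, and moves points by $2\cdot4^{-n}$. For Lipschitz $u$ the integral is therefore at most $2^{-n}\Lip(u)\|\kappa'\|_{L^1}$ in modulus. For $u=\alpha(t)\beta(\sigma)$ it equals
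$$\int\alpha\dive\bigl(\chi_{A_1}\kappa(2^nt_n)\partial_{t_n}\bigr)\dd\mm_1\cdot\int_{A_2}\beta\sigma_n\dd\mm_2.$$
The first factor is bounded by $\int|\nabla\alpha|\dd\mm_1$. The second tends to $0$, because $\sigma_n\to0$ weakly$^*$ in $L^\infty(\mm_2)$. This proves the claim.

Applying \eqref{eq:grad} to $f-u$, and letting first $n\to\infty$ and then $\kappa\uparrow1$, we get $\int_A|\nabla(f-u)|\dd\mm\geq\mm(A)$. Finite disjoint unions of such sets $A$ form an algebra that generates the Borel sets. Hence $|\nabla(f-u)|\geq1$ a.e., and the choice $u=0$ gives $|\nabla f|=1$.
\end{proof}

Strong density can fail even when the Sobolev space is separable.

\begin{proposition}
There is a distance $\sfd$ on $X_1$, inducing the product topology, with the following property. For $1\leq p<\infty$ the space $W^{1,p}(X_1,\sfd,\mm_1)$ is separable and contains $f(t)=\sum_nt_n$, and $|\nabla(f-u)|=1+|\nabla u|$ a.e.\ for every Lipschitz $u$.
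\end{proposition}

\begin{proof}
Put $\|t\|_s=\sup_k|t_1+\dots+t_k|$ and $L_n=2^{-n}+4^{-n}$. Define
$$\sfd(t,t')=\inf\bigl\{\|t-t'+(j_nL_n)_n\|_s\;:\;j\in\mathbb Z^{\mathbb N}\bigr\}.$$
Since $|t_n|\leq2\|t\|_s$, this is a distance. It is bounded by $\sfd_1$, so by compactness it induces the same topology.

If $\sfd(t,t')<4^{-k}/2$, only the sequences with $j_1=\dots=j_k=0$ matter in the infimum. Hence a $C^1$ function $\psi$ of $t_1,\dots,t_k$ is Lipschitz, with $\lip_0\psi\leq|(\partial_n\psi)_n|_{(k)}$. Here
$$|a|_{(k)}=\sum_{n<k}|a_n-a_{n+1}|+|a_k|$$
is the dual norm of $\|\cdot\|_s$ on $\R^k$. As $k\to\infty$ it increases to $|a|_{bv}=\sum_n|a_n-a_{n+1}|+|\lim_na_n|$, the norm of the separable Banach space $bv$.

Let $\varphi\in W^{1,p}$. We test \eqref{eq:grad} with $\bb=\zeta\sum_{n\leq k}c_n\partial_n$. Here $\zeta$ is a smooth function of finitely many coordinates that vanishes near the faces $t_n\in\{0,2^{-n}\}$ for which $c_n\neq0$. Since $|\bb|_0\leq|\zeta|\,\|c\|_s$, we find that $\varphi$ has weak partial derivatives and that
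$$G:=|(\partial_n\varphi)_n|_{bv}\leq|\nabla\varphi|.$$

Let $\mathbb E_k$ be the conditional expectation given $t_1,\dots,t_k$. Then $\mathbb E_k\varphi$ is a classical Sobolev function on a $k$-dimensional box, with $|(\partial_n\mathbb E_k\varphi)_n|_{(k)}\leq\mathbb E_kG$. Approximating it by $C^1$ functions and letting $k\to\infty$, we see that $G$ is a relaxed gradient of $\varphi$. So $|\nabla\varphi|=G$, and $W^{1,p}$ embeds isometrically in the separable space $L^p(\mm_1)\times L^p(\mm_1;bv)$.

The partial sums of $f$ have $\lip_0\leq1$, so $f\in W^{1,p}$, and $\partial_nf=1$ for all $n$. Let $u$ be Lipschitz. The two endpoints of a full segment in the direction $t_n$ are at distance at most $4^{-n}$. So $|\int\zeta\,\partial_nu\dd\mm_1|\leq2^{-n}\Lip(u)\|\zeta\|_\infty$ whenever $\zeta$ does not depend on $t_n$. The functions $\partial_nu$ are uniformly bounded and converge a.e., so their limit is $0$. Hence $|(1-\partial_nu)_n|_{bv}=1+|(\partial_nu)_n|_{bv}$.
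\end{proof}

\subsection{The role of rearrangement invariance}

Rearrangement invariance cannot be dropped from Theorem \ref{thm:main}(ii), even in the plane. The example is of the type introduced by Zhikov \cite{Zh}. Let $X=[-1,1]^2$ with the Euclidean distance and Lebesgue measure. Put $S=\{x_1x_2>0\}$, $\omega=1+\chi_S/|x|$ and $E=L^1(\omega\,\mathrm dx)$.

Let $f$ be a smooth function of the polar angle, equal to $1$ on the first quadrant and to $0$ on the third. The modulus $g$ of its classical gradient vanishes on $S$ and is at most $C/|x|$, so $g\in E$. The Lipschitz functions $u_n=f\min\{1,(n|x_2|-1)^+\}$ converge to $f$ in $E$ and have $\lip_1u_n\leq g$. Exchanging the variables, we conclude that $f\in W^{1,E}_\times$.

Now consider the segments from $-re^{\mathrm i\vartheta}$ to $re^{\mathrm i\vartheta}$, with $(r,\vartheta)$ uniformly distributed in $(\delta,2\delta)\times(0,\pi/2)$. Their law is an $E'$-plan, whose barycenter has density at most $\chi_{S\cap B_{2\delta}(0)}/|x|$. A weak upper gradient $\tilde g\in E$ of $f$ would satisfy $1\leq\int_{B_{2\delta}(0)}\tilde g\,\omega\dd x$ for all small $\delta$, which is impossible. Hence $f\notin W^{1,E}$.

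\end{document}
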